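\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\PP{\mathbf{P}}
\def\MM{\mathcal{M}}
\def\HD{\mathrm{HD}}
\def\NWM{\mathrm{NWM}}
\def\Sob{\mathrm{Sob}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\epsilon{\varepsilon}

\begin{document}

\title{Exceptional directions for weak mixing in translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on any translation surface of genus $g$ without a circle
factor, the directions that are not weak mixing have Hausdorff dimension at
most a constant $d_g<1$. Weak mixing holds with a polynomial rate outside a
set of directions of dimension less than one if and only if the tautological
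plane is Diophantine. This covers all non-arithmetic Veech surfaces. For
Veech surfaces with quadratic trace field we identify the dimension of the
non-weak mixing directions. For the regular pentagon it is at least $5/6$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Weak mixing directions for rational billiards}
The phase space of the billiard in a rational polygon is foliated by
invariant surfaces. Unfolding identifies the motion on them with the
directional flows of one translation surface. Almost all of these flows are
uniquely ergodic \cite{KMS}, and the exceptions have Hausdorff dimension at
most $1/2$ \cite{Ma92}.

Weak mixing has an evident obstruction: the unfolding may have a
\emph{circle factor}, that is, a non-constant affine map to $\R/\Z$.
For regular polygons with $n\neq3,4,6$ sides, Avila and Delecroix \cite{AD}
proved weak mixing outside a set of directions of dimension less than one.
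Arana-Herrera, Chaika and Forni \cite{ACF} then proved weak mixing in almost
every direction whenever there is no circle factor, and listed the polygons
that have one. In their generality we obtain a dimension bound and, for
algebraic polygons, a rate.

\begin{theorem}\label{thm:billiard}
Let $P$ be a rational polygon whose unfolding has no circle factor. Then the
billiard in $P$ is weak mixing outside a set of directions of dimension at
most $d$, where $d<1$ depends only on the angles of $P$. If the side lengths
of $P$ are algebraic, it is polynomially weak mixing outside a set of
directions of dimension less than one.
\end{theorem}

\subsection{Translation surfaces without a circle factor}
Let $X$ be a translation surface with flat coordinates $x,y$. The classes of
$dx$ and $dy$ span the \emph{tautological plane} $V\subset H^1(X;\R)$. A
circle factor exists exactly when $V$ contains a non-zero integer class, and
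then no direction is weak mixing. Let $\NWM(X)$ be the set of directions
that are not weak mixing.

The main theorem of \cite{AD} states that $\HD(\NWM(X))<1$ for each
non-arithmetic Veech surface. That of \cite{ACF} states that $\NWM(X)$ has
measure zero for each surface without a circle factor. Our first result
contains both, and its proof uses neither.

\begin{theorem}\label{thm:main}
For every $g\geq2$ there is $d_g<1$ such that $\HD(\NWM(X))\leq d_g$ for
every translation surface $X$ of genus $g$ without a circle factor.
\end{theorem}

Write $\|F\|$ for the $L^2$ norm of a function, and put
$\|F\|_\Sob^2=\|F\|^2+\|\partial_xF\|^2+\|\partial_yF\|^2$. A directional
flow $\phi_t$ is \emph{polynomially weak mixing} if there are $C,\alpha>0$
such that the spectral measure of every $F$ of zero mean satisfies
\begin{equation}\label{eq:holder}
\sigma_F([\nu-r,\nu+r])\leq Cr^\alpha\|F\|_\Sob^2\qquad(\nu\in\R,\ r>0).
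\end{equation}
This implies
$\frac1T\int_0^T|\langle F\circ\phi_t,G\rangle|^2dt
=O(T^{-\alpha}\|F\|_\Sob^2\|G\|^2)$.
Fix a norm $|\cdot|$ on $H^1(X;\R)$. We call $X$ \emph{Diophantine} if there
are $c,A>0$ such that $\dist(n,V)\geq c|n|^{-A}$ for all non-zero integer
classes $n$.

\begin{theorem}\label{thm:poly}
For a translation surface $X$ the following are equivalent:
\begin{enumerate}
\item $X$ is Diophantine;
\item some direction is polynomially weak mixing;
\item all directions outside a set of dimension less than one are
polynomially weak mixing, with a common exponent $\alpha$.
\end{enumerate}
\end{theorem}

If $V$ is defined over a number field and contains no non-zero integer
class, then $X$ is Diophantine by Liouville's inequality. Since the angles
of a polygon determine the genus of its unfolding,
Theorem~\ref{thm:billiard} follows. Polynomial weak mixing was known for
typical surfaces \cite{BS,Fo22}. The case of non-arithmetic Veech surfaces,
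which Theorem~\ref{thm:poly} covers, was posed as a problem by Forni
\cite[Section 2]{Fo23}.

One might hope for Masur's bound $1/2$ in Theorem~\ref{thm:main}. This
fails. Let $X$ be a Veech surface with Veech group $\Gamma$ and quadratic
trace field. Let $\gamma\mapsto\gamma^\sigma$ be Galois conjugation, and let
$\lambda\in(0,1)$ be the Lyapunov exponent of the conjugate of $V$. It is
shown in \cite{AD} that $\HD(\NWM(X))>0$.

\begin{theorem}\label{thm:exact}
For a Veech surface with quadratic trace field,
\[
\HD(\NWM(X))=\limsup_{R\to\infty}
\frac{\log\#\{\gamma\in\Gamma:\ \|\gamma\|\leq R,\ \|\gamma^\sigma\|\leq e\}}
{2\log R}\ \geq\ 1-\frac\lambda2 .
\]
The directions with a non-constant continuous eigenfunction have the same
dimension.
\end{theorem}

For the regular pentagon and octagon $\lambda=1/3$ \cite{Ba}. For the Prym
surfaces of genus $3$ and $4$, $\lambda=1/5$ and $1/7$ \cite{Mo14}. Hence
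necessarily $d_2\geq5/6$, $d_3\geq9/10$ and $d_4\geq13/14$.

\subsection{Further comments}
By Veech's criterion \cite{Ve84}, an eigenvalue $\nu$ forces $\nu\,dy$ to be
close to an integer class $n$ whenever the Teichm\"uller geodesic is in a
compact set. As in \cite{AF,CF,ACF}, we play this against the growth of the
component $n^\perp$ transverse to $V$. The difficulty is that $n$ can change
during an excursion, and the new $n^\perp$ could be extremely small. On
Veech surfaces $n$ does not change \cite{AD}. In general we allow changes,
but show that the eigenfunction is close to the harmonic map to the circle
in the class $n$. Distinct classes give nearly orthogonal maps, so
$\log\|n^\perp\|$ cannot drop by much more than the length of the excursion.

For Theorem~\ref{thm:poly} there is no eigenfunction, and we show instead
that large drops are improbable. We enumerate the candidates for $\nu$ by an
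Erd\H{o}s--Kahane argument, which Bufetov and Solomyak introduced in this
subject \cite{BS}. Section~\ref{sec:spectral} is a version of the
quantitative Veech criterion of \cite{BS,Fo22}.

Our constant $d_g$ is not explicit, and we have not decided whether it can
be taken independent of $g$. By Theorem~\ref{thm:exact}, that would imply a
positive lower bound for $\lambda$ over quadratic Veech surfaces of all
genera. We have no formula for the dimension in higher degree.

\section{Preliminaries}

\subsection{The Teichm\"uller disc}
Surfaces have area one and genus at least two. (On a torus all three
statements of Theorem~\ref{thm:poly} are false.) The set of cone points is
$\Sigma$. For $z=s+i\tau$ in the upper half-plane $\HH$, let $X_z$ be the
surface with flat coordinates $\tau^{-1/2}(x+sy)$ and $\tau^{1/2}y$. Its
horizontal and vertical fields are $\tau^{1/2}\partial_x$ and
$\tau^{-1/2}\xi_s$, where
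\[
\xi_s=\partial_y-s\,\partial_x .
\]
Applying our results to finitely many rotations of $X$, we need only
consider the flows of $\xi_s$ with $s\in[0,1)$.

The surfaces $X_z$ share their area measure, the lattice $L=H^1(X;\Z)$, the
plane $V$ and its symplectic complement $V^\perp$. Write
$c=c^\parallel+c^\perp$ accordingly, and regard $c^\parallel$ as a constant
form. Let $|\omega|_z$ be the $L^2$ norm of a $1$-form on $X_z$, let
$\omega_{c,z}$ be the harmonic representative of $c$, and let
$\|c\|_z=|\omega_{c,z}|_z$ be the Hodge norm. It is the least norm of a
closed representative, and it makes $V$ and $V^\perp$ orthogonal. If $d$ is
the distance of the metric $|dz|/2\tau$, then
\begin{gather}
|\omega|_w\leq e^{d(z,w)}|\omega|_z,\qquad
\|c\|_w\leq e^{d(z,w)}\|c\|_z,\label{eq:lip}\\
\|p\,dx+q\,dy\|_{s+i\tau}^2=\tau p^2+\tau^{-1}(q-ps)^2.\label{eq:taut}
\end{gather}
The second inequality in \eqref{eq:lip} is strict if $z\neq w$ and
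$0\neq c\in V^\perp$ \cite{Fo02}.

\subsection{Dyadic intervals}
Let $I_k=I_k(s)$ be the dyadic interval of length $2^{-k}$ containing $s$.
We call $k$ its generation, and also think of $k$ as time. For $I=[a,b)$ put
$X_I=X_{a+i|I|}$, and let $\PP_I$ be normalized Lebesgue measure on $I$.
Write $\|\cdot\|_k$ for the Hodge norm of $X_{I_k}$. By \eqref{eq:lip} it is
within a factor $2$ of both $\|\cdot\|_{k+1}$ and $\|\cdot\|_{s+i2^{-k}}$.
For a set $K$ of surfaces, let $K^+$ be its image under all matrices in
$\SL(2,\R)$ of norm at most $2$.

We use the following covering principle. If $Z_N$ is a union of intervals of
generation $N$ with measure $O(2^{-cN})$, where $0<c\leq1$, then
$\HD(\limsup Z_N)\leq1-c$.

\subsection{The cylinder subspace}
Let $W=W(X)\subset H^1(X;\R)$ be the span of the Poincar\'e duals of the core
curves of cylinders. It is rational and constant along the
$\SL(2,\R)$-orbit.

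\begin{lemma}\label{lem:VW}
We have $V\subset W$.
\end{lemma}

\begin{proof}
Let $c$ vanish on all core curves. We must show that $c\in V^\perp$.
Represent $c$ by a smooth closed form $\omega$ vanishing near $\Sigma$. Let
$\xi$ be a uniquely ergodic direction without saddle connections. Directions
of cylinders are dense \cite{Ma86}, so there are core curves whose
directions tend to $\xi$. A straight line spends a fraction $O(\rho)$ of its
time within $\rho$ of $\Sigma$. Thus any limit of the normalized length
measures of these curves gives no mass to $\Sigma$. Being $\xi$-invariant,
it is the area. Hence $\int\omega(\xi)=0$. Two such directions give the
result.
\end{proof}

\subsection{Recurrence}
We use the following results of Eskin, Mirzakhani and Mohammadi
\cite[Theorems 2.1, 2.2 and Proposition 2.13]{EMM}.

\begin{theorem}\label{thm:EMM}
In a stratum, every $\SL(2,\R)$-orbit closure is an affine invariant
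submanifold, and every closed invariant set is a finite union of them. For
each such submanifold $\mathcal N$, possibly empty, there is a rotation
invariant function $\Phi\geq1$ on its complement with these properties. It
is bounded on compact subsets of the complement, and its sublevel sets are
relatively compact there. It changes by a bounded factor under bounded
elements of $\SL(2,\R)$. Finally, there is $b$ such that for each $c>0$ and
all large $t$, its mean over the circle of radius $t$ about any $Y$ in the
Teichm\"uller disc is at most $c\,\Phi(Y)+b$.
\end{theorem}

Fix an affine invariant submanifold $\MM$, and let $\MM^*\subset\MM$ be the
set where $\dim W$ is maximal. Cylinders persist under small deformations,
so $\MM^*$ is open in $\MM$ and invariant, and $W$ is locally constant on
it. Thus for each compact $K\subset\MM^*$ there is $m=m(K)\in(0,1)$ such
that, on surfaces of $K^+$,
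\begin{equation}\label{eq:m}
\text{$\|n\|\geq m$ for $n\in L\setminus\{0\}$,\qquad
$\|n^\perp\|\geq m$ for $n\in L\setminus W$.}
\end{equation}
Here the norm is the Hodge norm, and the second bound uses
Lemma~\ref{lem:VW}.

The set $\MM\setminus\MM^*$ is a finite union of affine invariant
submanifolds of smaller dimension. From now on $\Phi$ is the sum of the
functions attached to these and to the empty set. The next lemma is in the
manner of \cite{At,AAEKMU}. Its constants do not depend on $X\in\MM^*$.

\begin{lemma}\label{lem:rec}
For every $\eta>0$ there are a compact $K\subset\MM^*$ and $C,c>0$ such
that, for $I$ of generation $k$ and $j\geq1$,
\[
\PP_I\bigl(\#\{k\leq l<k+j:\ X_{I_l}\notin K\}\geq\eta j\bigr)
\leq C\,\Phi(X_I)\,2^{-cj}.
\]
Moreover, there is $C_0$ such that non-zero elements of $L$ and of
$\Lambda^2L$ have norm at least $C_0^{-1}\Phi(Y)^{-C_0}$ on any $Y\in\MM^*$.
\end{lemma}

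\begin{proof}
The mean of $\Phi$ along $[0,1]+ie^{-2t}$ is at most a constant times its
mean over the circle of radius $t$ about $i$. So there are $p,b$ such that
the mean of $\Phi(X_{I_{k+p}})$ over $I$ is at most $\Phi(X_I)/8+b$.

Choose $M$ with $1+b/M\leq2^{\eta/2}$. In $p$ steps the conditional mean of
$\Phi+M$ is multiplied by at most $2^{\eta/2}$, and by at most $1/4$ if
initially $\Phi>8(b+M)$. Let $S$ count the occurrences of this last
condition among the times $k,k+p,\dots,k+(l-1)p$. The mean of $4^S$ is then
at most $(\Phi(X_I)+M)2^{\eta l/2}$, so
$\PP_I(S\geq\eta l/2)\leq(\Phi(X_I)+M)2^{-\eta l/2}$. It suffices to let $K$
contain all surfaces within $p$ steps of $\MM\cap\{\Phi\leq8(b+M)\}$.

The inequality for the mean also shows that the set $\{\Phi\leq2b\}$ can be
reached from $Y$ in $O(1+\log\Phi(Y))$ steps. This gives the last assertion.
\end{proof}

\section{Eigenfunctions and harmonic maps}

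For $n\in L$ put $u_{n,z}=\exp(2\pi i\int\omega_{n,z})$. This is a continuous
map from $X$ to the unit circle, defined up to a constant factor. We write
$u_{n,Y}$ for the same object on any surface $Y$.

\begin{lemma}\label{lem:orth}
If $|\int u_{n,z}\overline{u_{n',w}}\,|\geq1/2$, then
\[
\|n-n'\|_w\leq3\bigl(e^{d(z,w)}\|n^\perp\|_z+\|n'^\perp\|_w\bigr).
\]
\end{lemma}

\begin{proof}
The function $u=u_{n,z}\overline{u_{n',w}}$ satisfies
$du=2\pi i(\theta+\omega)u$, where $\theta=(n-n')^\parallel$ is constant and
$\omega=\omega_{n^\perp,z}-\omega_{n'^\perp,w}$. Let $*$ be the Hodge star of
$X_w$. The form $*\theta$ is closed and $u$ is bounded, so Stokes' theorem
gives $\int du\wedge*\theta=0$. That is,
\[
|\theta|_w^2\int u=-\int u\,\omega\wedge*\theta .
\]
Hence $|\theta|_w\leq2|\omega|_w$ and
$\|n-n'\|_w\leq|\theta+\omega|_w\leq3|\omega|_w$. Now apply \eqref{eq:lip}.
\end{proof}

The next lemma is Veech's criterion, supplemented by a description of the
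eigenfunction. Let $Y(\rho)$ be the set of points of $Y$ at distance more
than $\rho$ from $\Sigma$, and let $\psi_r$ denote the horizontal flow.

\begin{lemma}\label{lem:criterion}
Given a compact set $K$ in a stratum and $\epsilon>0$, there is $\delta>0$
with the following property. Let $Y\in K$, and let $f$ be an eigenfunction
of its vertical flow with $|f|=1$ and $\|f\circ\psi_r-f\|\leq\delta$ for
$|r|\leq1$. Then there is an integer class $n$ with
$\|n^\perp\|_Y\leq\epsilon$ and, for a suitable constant factor,
$\|f-u_{n,Y}\|\leq\epsilon$.
\end{lemma}

\begin{proof}
Choose $\rho<1/4$ so that, on surfaces of $K$, saddle connections are longer
than $20\rho$ and $Y\setminus Y(6\rho)$ has area less than $\epsilon^2/16$.
Implied constants depend on $K$ and $\rho$, but not on the eigenvalue $\nu$.

The square of side $4\rho$ centered at a point of $Y(3\rho)$ is embedded and
avoids $\Sigma$. On it, $f=e^{2\pi i\nu y}F(x)$ almost everywhere, in the
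coordinates of $Y$. By hypothesis $\iint|F(x)-F(x')|^2=O(\delta^2)$, so $F$
is $O(\delta)$-close in $L^2$ to a constant of modulus one.

Let $\tilde f$ be the average of $f\circ\psi_r$ against a fixed smooth
probability density supported in $(-\rho,\rho)$. Then
$\|\tilde f-f\|\leq\delta$. By the local description, $\tilde f$ is smooth on
$Y(3\rho)$, and there
\[
|\tilde f|=1+O(\delta),\qquad
\tfrac1{2\pi}\,d\arg\tilde f=\nu\,dy+\beta,
\]
with $\beta$ closed and $O(\delta)$ pointwise.

The integral of $\beta$ around a cone point is an integer and is
$O(\delta)$, so it vanishes. Thus $\beta$ has a primitive of size
$O(\delta)$ on the annulus between radii $3\rho$ and $6\rho$. Cutting off
this primitive, we get a closed form $\beta'=O(\delta)$ on $Y$ equal to
$\beta$ on $Y(5\rho)$. Every cycle can be moved into $Y(5\rho)$, so
$n=[\nu\,dy+\beta']$ is integral, and $\|n^\perp\|_Y=O(\delta)$.

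With the right constant, $u=\exp(2\pi i\int(\nu\,dy+\beta'))$ equals
$\tilde f/|\tilde f|$ on the connected set $Y(5\rho)$. So
$\|f-u\|\leq\epsilon/2+O(\delta)$. Finally, $\nu\,dy+\beta'$ differs from its
harmonic part by the exact part $dh$ of $\beta'$, which has $L^2$ norm
$O(\delta)$. The Poincar\'e inequality holds uniformly on $K$, so we may
take $\|h\|=O(\delta)$. Then $\|u-u_{n,Y}\|=O(\delta)$.
\end{proof}

\section{Growth of the Hodge norm and large deviations}

The inequality below is a consequence of Forni's variational formulas
\cite{Fo02}, and the use of cylinders goes back to \cite[Lemma 4.4]{Au}. We
give a direct proof. Derivatives are Euclidean.

\begin{lemma}\label{lem:subh}
For $v\in W\setminus\{0\}$, the function $U(z)=\log\|v\|_z$ is real analytic
and non-constant, and $\Delta U\geq2|\nabla U|^2$.
\end{lemma}

\begin{proof}
Choose a real symplectic basis $a_j,b_j$ of homology with $v(a_j)=0$, and
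put $p=(v(b_j))_j$. The period matrix $\Pi(z)$ of $X_z$ is holomorphic in
$z$, and $P=\Im\Pi$ is positive definite. For $q\in\R^g$ let $\Omega_q$ be
the holomorphic form with $a$-periods $q$. Its real and imaginary parts have
squared norm $q\cdot Pq$, and $v=[\Im\Omega_q]$ for $q=P^{-1}p$. Hence
\[
e^{-2U}=(p\cdot P^{-1}p)^{-1}=\min\{q\cdot Pq:\ q\cdot p=1\}.
\]
This is real analytic. It is also superharmonic, as a minimum of harmonic
functions, which gives the inequality.

Suppose $U$ is constant, say zero, and let $q$ be the minimizer at one
point. By the minimum principle $q\cdot Pq\equiv1$. So $q$ is the minimizer
everywhere, and $Pq\equiv p$. Then the holomorphic function $\Pi q$ is
constant. The class $v'=[\Re\Omega_q]$ is therefore independent of $z$, has
norm one for all $z$, and pairs non-trivially with $v$.

If a cylinder has core $\gamma$, then $\|v'\|_z^2$ is at least
$v'(\gamma)^2$ times the ratio of its height to its circumference on $X_z$.
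This ratio is unbounded, so $v'(\gamma)=0$. Thus $v'$ pairs trivially with
$W$, a contradiction.
\end{proof}

We turn $U$ into a dyadic submartingale, by analogy with Makarov's treatment
of Bloch functions \cite{Mak}. Let $X\in\MM^*$, and let $I_\pm$ be the
halves of $I$.

\begin{lemma}\label{lem:mart}
For $v\in W\setminus\{0\}$ there are numbers $M_v(I)$ such that
\begin{gather*}
\bigl|M_v(I)-\log\|v\|_{s+i|I|}\bigr|\leq2\qquad(s\in\overline I),\\
b_v(I):=\tfrac12\bigl(M_v(I_-)+M_v(I_+)\bigr)-M_v(I)\geq0 .
\end{gather*}
For each compact $K\subset\MM^*$ there is $\kappa>0$, depending only on $K$,
such that $b_v(I)\geq\kappa$ whenever $X_I\in K$.
\end{lemma}

\begin{proof}
For $I=[a,b)$ of length $\ell$, put
\[
M_v(I)=\frac1\ell\int_a^b(U-\tau U_\tau)(s+i\ell)\,ds
-\frac1\ell\int_0^\ell\tau\bigl(U_s(b+i\tau)-U_s(a+i\tau)\bigr)\,d\tau .
\]
By \eqref{eq:lip}, $|\nabla U|\leq1/2\tau$, which gives the first estimate.
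Integration by parts gives
\[
b_v(I)=\frac1\ell\int_a^b\!\!\int_{\ell/2}^{\ell}\tau\,\Delta U\,d\tau\,ds
\geq\int_a^b\!\!\int_{\ell/2}^{\ell}|\nabla U|^2\,d\tau\,ds .
\]
Since $X_{a+\ell z}=(X_I)_z$, the last integral is a continuous function of
the surface $X_I$ and the line $\R v$. It is positive by
Lemma~\ref{lem:subh}, and the projectivization of $W$ over $K$ is compact.
\end{proof}

Fix the set $K_0$ given by Lemma~\ref{lem:rec} for $\eta=1/2$, and a
corresponding $\kappa\leq1$. Even if $v$ is allowed to depend on $I_k$, the
functions
\[
D_k(s)=M_v(I_{k+1})-M_v(I_k)-b_v(I_k)
\]
are martingale differences bounded by $2$. By Azuma's inequality, a sum of
at most $j$ of them, starting from the generation of $I$, satisfies
\begin{equation}\label{eq:azuma}
\PP_I\Bigl(\sum D_k\leq-\kappa j/4\Bigr)\leq e^{-\kappa^2j/128}.
\end{equation}

\begin{proposition}\label{prop:exp}
There are $C$ and $c_1\in(0,1)$ such that, for $I$ of generation $k$,
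$j\geq1$, and any non-zero $v$ in $W$ or in $V\otimes V^\perp$,
\[
\PP_I\bigl(\|v\|_{k+j}\leq2^{c_1j}\|v\|_k\bigr)\leq C\,\Phi(X_I)\,2^{-c_1j}.
\]
\end{proposition}

\begin{proof}
Replacing $X$ by $X_I$, assume $k=0$. By Lemma~\ref{lem:rec} we need only
consider those $s$ for which $X_{I_l}\in K_0$ for at least half of the times
$l<j$. If $v\in W$, then outside the event in \eqref{eq:azuma} we have
$\log\|v\|_j\geq\log\|v\|_0+\kappa j/4-4$.

Now let $v=dx\otimes v_1+dy\otimes v_2$. As in \eqref{eq:taut},
$\|v\|_{s+i\tau}\geq\tau^{-1/2}\|v_2-sv_1\|_{s+i\tau}$. The right side does
not decrease when $\tau=2^{-l}$ is halved. By the strict form of
\eqref{eq:lip} and compactness, it gains a fixed factor $\theta>1$ when
$X_{I_l}\in K_0$. So $\|v\|_j\geq\frac12\theta^{j/2}\|v_2-sv_1\|_0$.
Finally, $\|v_2-sv_1\|_0\geq\theta^{-j/4}\|v\|_0$ outside a set of $s$ of
measure $O(\theta^{-j/4})$.
\end{proof}

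\section{Weak mixing outside a set of positive codimension}

We prove Theorem~\ref{thm:main}. There are finitely many strata in each
genus. By Theorem~\ref{thm:EMM} and induction on $\dim\MM$, it is enough to
find a bound that depends only on $\MM$ and holds for all $X\in\MM^*$
without a circle factor.

\subsection{Reduction to nearby eigenfunctions}
Take $\eta=\kappa/24$ and the corresponding set $K$ of Lemma~\ref{lem:rec}.
Put $\epsilon=m(K)/100$, and let $\delta$ be given by
Lemma~\ref{lem:criterion} for $K^+$ and $\epsilon$.

Discard the non-ergodic parameters $s$, which have dimension at most $1/2$
\cite{Ma92}. Discard also those for which
\begin{equation}\label{eq:freq}
\#\{k<N:X_{I_k}\notin K_0\}\leq N/2,\qquad
\#\{k<N:X_{I_k}\notin K\}\leq\eta N
\end{equation}
fails for infinitely many $N$. By Lemma~\ref{lem:rec}, their dimension is
bounded away from one in terms of $\MM$ alone.

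For each remaining $s$ that is not weak mixing, choose an eigenfunction
$f_s$ of $\xi_s$ with $|f_s|=1$ and $\int f_s=0$. The space $L^2(X)$ is
separable, and the horizontal flow $\psi_r$ of $X$ is strongly continuous on
it. So these parameters are covered by countably many sets $E$ with the
following properties. The set $E$ lies in a dyadic interval $I_*$, of some
generation $k_0$, with $X_{I_*}\in K$, and for $s,s'\in E$
\[
\|f_s-f_{s'}\|\leq1/10,\qquad
\|f_s\circ\psi_r-f_s\|\leq\delta\quad(|r|\leq2^{-k_0/2}).
\]
We fix one such set and show that $\HD(E)\leq1-\kappa^2/100$.

\subsection{Changes of the integer class}
Call a dyadic interval $I\subset I_*$ \emph{active} if it meets $E$ and
$X_I\in K$. For such an $I$ choose $s\in I\cap E$ and put $w_I=s+i|I|$.
Lemma~\ref{lem:criterion}, applied to $f_s$ on $X_{w_I}\in K^+$, gives
$n_I\in L$ with
\[
\|f_s-u_{n_I,w_I}\|\leq\epsilon,\qquad\|v_I\|_{w_I}\leq\epsilon,
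\qquad\text{where }v_I=n_I^\perp .
\]
We have $n_I\neq0$ because $\int f_s=0$. Hence $v_I\neq0$, as there is no
circle factor. Also $v_I\in W$, by \eqref{eq:m} and Lemma~\ref{lem:VW}.

Let $J\subsetneq I$ be active, with $q$ generations strictly between them.
We claim that
\begin{equation}\label{eq:jump}
M_{v_J}(J)-M_{v_I}(J)\geq-3q .
\end{equation}
This is clear if $n_I=n_J$. Otherwise put $d=d(w_I,w_J)\leq1+q/2$. The two
harmonic maps are within $3/10$ of each other in $L^2$, so
Lemma~\ref{lem:orth} gives
\[
100\epsilon\leq\|n_J-n_I\|_{w_I}\leq3\bigl(e^d\|v_J\|_{w_J}+\epsilon\bigr).
\]
Thus $e^d\|v_J\|_{w_J}\geq32\epsilon$. This forces $d>3$, hence $q>4$. It
also gives $\|v_J\|_{w_J}\geq e^{-2d}\|v_I\|_{w_J}$. The left side of
\eqref{eq:jump} is therefore at least $-2d-4\geq-3q$.

\subsection{The dimension estimate}
For an inactive $I\subset I_*$, let $v_I$ be the vector of the smallest
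active interval containing it. Define $D_k$ on $I_*$ using $v=v_{I_k}$.

Let $s\in E$. Then $I_k(s)$ is active exactly when $X_{I_k}\in K$. Take $N$
large with $I_N$ active. Summing increments, and using \eqref{eq:freq} and
\eqref{eq:jump}, we get
\[
2\geq M_{v_{I_N}}(I_N)\geq
M_{v_{I_*}}(I_*)+\sum_{k=k_0}^{N-1}D_k+\kappa(N/2-k_0)-3\eta N .
\]
Since $3\eta=\kappa/8$, the sum of the $D_k$ is at most $-\kappa N/4$ for
infinitely many $N$. By \eqref{eq:azuma} and the covering principle,
$\HD(E)\leq1-\kappa^2/100$. This proves Theorem~\ref{thm:main}.\qed

\section{Polynomial weak mixing}

\subsection{The Diophantine condition is necessary}
Suppose \eqref{eq:holder} holds for a unit field $\xi$. Let $0\neq n\in L$,
with Hodge norms taken on $X$. We may assume $\|n^\perp\|_X<\|n\|_X/3$. Then
$u=u_{n,X}$ has $|\int u|<1/2$, by Lemma~\ref{lem:orth} with $n'=0$.

For $\nu=n^\parallel(\xi)$ we have
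$\|\xi u-2\pi i\nu u\|\leq2\pi\|n^\perp\|_X$. By Chebyshev's inequality,
$F=u-\int u$ has $\sigma_F([\nu-r,\nu+r])\geq1/2$ for every
$r>2\|n^\perp\|_X$. As $\|F\|_\Sob=O(\|n\|_X)$, the product
$\|n^\perp\|_X^\alpha\|n\|_X^2$ is bounded below. So $X$ is Diophantine.

It remains to prove that (1) implies (3) in Theorem~\ref{thm:poly}.

\subsection{Non-resonant times}
Let $X$ be Diophantine with exponent $A$, and let $\MM$ be its orbit
closure. Then $X\in\MM^*$. Given a compact $K\subset\MM^*$, a number
$\epsilon<m(K)/10$ and a pair $(s,\nu)$, call the time $k$ \emph{thick} if
$X_{I_k}\in K$. Call it \emph{resonant} if it is thick and
$\|n-\nu\,dy\|_k\leq\epsilon$ for some $n\in L$. By \eqref{eq:m}, this $n$ is
unique and lies in $W$. We call it the class at time $k$.

\begin{proposition}\label{prop:nonres}
There are $\eta>0$, $K$, $\epsilon$ and a set of dimension less than one
such that the following holds for each $s$ outside this set and all large
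$N$. For every $\nu$ with $2^{-\eta N}\leq|\nu|\leq2^{\eta N}$, at least
$\eta N$ of the times $k<N$ are thick and not resonant.
\end{proposition}

\begin{proof}
\emph{Step 1: constants.} A \emph{window} is an integer interval $[k,k+j]$,
and $j$ is its length. Call it \emph{deep} if $\Phi(X_{I_k})>2^{\beta j}$.
By Lemma~\ref{lem:rec} we can fix $\beta\in(0,1)$ so that, for long windows
that are not deep:
\begin{itemize}
\item non-zero elements of $L$ and $\Lambda^2L$ have
$\|\cdot\|_k\geq2^{-c_1j/2}$;
\item at most $2^{c_1j/4}-3$ elements $\Xi\in\Lambda^2L$ have
$\|\Xi\|_k\leq2^{\beta j}$;
\item the bound in Proposition~\ref{prop:exp} is at most $2^{-3c_1j/4}$.
\end{itemize}
Put
\[
Q=\lceil10/c_1\rceil,\quad A_1=3A+5,\quad A_2=A_1+3+10/\beta,\quad
A_3=(A_2+2)Q,
\]
and fix an integer $R$ with $c_1R\geq A_3+3+(A+2)(Q+3)$. Take $\eta$ small in
terms of these constants. Then take $K$ from Lemma~\ref{lem:rec}, put
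$m=m(K)$, and take $\ell_0$ large in terms of all the preceding data.

Resonant times $k<k'$ with different classes satisfy
$m\leq(2^{k'-k}+1)\epsilon$. We choose $\epsilon$ last, so small that this
forces $k'-k>\ell_0$.

Call $(s,\nu)$ \emph{exceptional} if $\nu$ is in the stated range and at
most $2\eta N$ times $k<N$ are not resonant. The set $Z_N$ of $s$ that occur
in exceptional pairs is a union of intervals of generation $N$. By
Lemma~\ref{lem:rec} and the covering principle, it suffices to show that its
measure is exponentially small.

\medskip\noindent
\emph{Step 2: predicting $\nu$.} A \emph{code} consists of a number
$\mu_0\in\epsilon\Z$ with $|\mu_0|\leq2^{\eta N}$ and a word of length $N-1$
in the letters $0,+,-$, with at most $2\eta N$ non-zero letters. It defines
numbers $\mu_k$, depending only on $I_k(s)$, as follows. If the $k$-th
letter is $\pm$, put $\mu_k=\mu_{k-1}\pm\epsilon2^{-k/2}$. If it is $0$, take
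an integer class nearest to $\mu_{k-1}dy$ in $\|\cdot\|_k$, breaking ties by
a fixed rule, and let $\mu_k\,dy$ be its orthogonal projection to $\R\,dy$.

Every exceptional pair has a code with
\begin{equation}\label{eq:predict}
\|(\nu-\mu_k)\,dy\|_k=2^{k/2}|\nu-\mu_k|\leq\epsilon\qquad(k<N).
\end{equation}
Indeed, use the letter $0$ at resonant times, where by induction the nearest
class is the class at that time. At other times use the sign of
$\nu-\mu_{k-1}$.

\medskip\noindent
\emph{Step 3: bad windows.} Write a bivector as
$\Xi=h\,dx\wedge dy+\Xi'+\Xi''$, with $\Xi'\in V\otimes V^\perp$ and
$\Xi''\in\Lambda^2V^\perp$. For a given code, attach to the window
$[k,k+j]$ the non-zero vectors in the following list, which depends only on
$I_k$:
\begin{itemize}
\item[(a)] $n^\perp$, if $n$ is the only element of $L\cap W$ with
$\|n-\mu_kdy\|_k\leq2\epsilon$;
\item[(b)] $(n-\mu_kdy)^\parallel$, if $n$ is the only element of $L\cap W$
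with $\|n-\mu_kdy\|_k\leq2^{4j}$ and $\|n^\perp\|_k\leq2^{-A_3j}$;
\item[(c)] a generator of the group generated by all $n\in L\cap W$ with
$\|n\|_k\leq4^j$ and $\|n^\perp\|_k\leq2^{-A_2j}$, if this group is cyclic;
\item[(d)] $\Xi'$, for each $\Xi\in\Lambda^2L$ with
$\|\Xi\|_k\leq2^{\beta j}$.
\end{itemize}
Call the window \emph{bad} if it is deep or if some attached vector $v$ has
$\|v\|_{k+j}\leq2^{c_1j}\|v\|_k$. For $j\geq\ell_0$, Step 1 gives
\begin{equation}\label{eq:bad}
\PP_{I_k}\bigl([k,k+j]\text{ is bad and not deep}\bigr)\leq2^{-c_1j/2}.
\end{equation}

\medskip\noindent
\emph{Step 4: runs.} Fix an exceptional pair and its code. Split the
resonant times below $N$ into \emph{runs}, the maximal strings of successive
resonant times with the same class. For a run with first time $a$ and last
time $b$, put $H=b-a$ and $\ell=\lfloor H/R\rfloor$. Let $q$ be the number
of non-resonant times immediately before $a$. Every run except the first has
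$q\geq\ell_0$, so there are at most $2\eta N+1$ runs.

Discard the runs with $\ell\leq q$ or $b\leq N/4$. They contain at most
$R(4\eta N+1)+N/4+1$ times. So the remaining runs contain at least $N/2$
times, and each has $\ell\geq\ell_0$.

We claim that \emph{for each remaining run, some bad window in $[0,b]$ of
length at least $\ell$ meets $[a-H,b]$.} Suppose not, and let $n$ be the
class of the run. Then $n\neq0$, since $\|\nu\,dy\|_b>1$. As $[a,b]$ is not
bad, (a) gives
\begin{equation}\label{eq:tiny}
\|n^\perp\|_a\leq2^{-c_1H}.
\end{equation}
So $\|n^\perp\|_0\leq2^{a-c_1H}$, while $\|n\|_0\leq2^a+2^{\eta N}$. The
Diophantine condition yields $c_1H\leq(A+2)\max(a,2\eta N)$. As $b>N/4$ and
$\eta$ is small, we must have $a>2\eta N$. Thus the run is not the first,
and $a\geq(Q+3)\ell$.

Write $n^\parallel=p\,dx+p'dy$. Resonance at $b$ and \eqref{eq:taut} give
$|p'-ps-\nu|\leq2^{1-b/2}$. The last resonant time $k'<a$ has a different
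class, and $k'\geq a-\ell$. Hence
\[
m/2\leq\|n-\nu\,dy\|_{k'}\leq2^{1-k'/2}|p|+2^{2-H/2}+2^{\ell-c_1H},
\]
so $|p|\geq2^{k'/2}m/8$. Put $k=a-3\ell$ and
$B=2^{-k/2}|p|\geq2^\ell m/8$. By \eqref{eq:predict},
$|p'-ps-\mu_k|\leq3\cdot2^{-k/2}$. So $v=(n-\mu_kdy)^\parallel$ satisfies
\[
\|v\|_{k+\ell}\leq2\bigl(2^{-\ell/2}B+3\cdot2^{\ell/2}\bigr)\leq B\leq\|v\|_k .
\]
By \eqref{eq:predict} and \eqref{eq:tiny}, $n$ satisfies the inequalities in
(b) for the window $[k,k+\ell]$. This window is not bad, so a second class
satisfies them too. The difference is a non-zero $n'\in L\cap W$ with
$\|n'\|_k\leq2^{4\ell+1}$ and $\|n'^\perp\|_k\leq2^{1-A_3\ell}$.

Put $j=Q\ell$ and $k_1=k-j\geq\max(0,a-H)$. The window $[k_1,k]$ is not bad,
hence not deep, and $n'$ satisfies the inequalities in (c) for it. If the
group in (c) were cyclic, its generator $n_0$ would satisfy
\[
\|n_0\|_k\leq\|n'\|_k\leq2^{c_1j/2}\leq2^{c_1j}\|n_0\|_{k_1},
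\]
and the window would be bad. So two independent classes $n_1,n_2$ satisfy
these inequalities. For $\Xi=n_1\wedge n_2$ we get
\[
\|\Xi'\|_{k_1}\leq2^{(3-A_2)j},\qquad\|\Xi''\|_{k_1}\leq2^{-2A_2j},\qquad
2^{-j}\leq|h|\leq2^{4j}.
\]
The lower bound on $|h|$ comes from $\|\Xi\|_{k_1}\geq2^{-j/2}$.

The plane of $n_1,n_2$ is the graph of a linear map $V\to V^\perp$. At any
time $l$, this map has norm at most $\|\Xi'\|_l/|h|$, and
$\|\Xi''\|_l\leq\|\Xi'\|_l^2/|h|$. Therefore
\begin{equation}\label{eq:plucker}
\|\Xi'\|_l\leq1\quad\Longrightarrow\quad\|\Xi\|_l\leq2^{5j}.
\end{equation}
If $\|\Xi'\|_0\leq1$, Minkowski's theorem gives a non-zero
$n_3\in\Z n_1+\Z n_2$ with $\|n_3\|_0\leq2^{3j}$, and then
$\|n_3^\perp\|_0\leq2^{4j}\|\Xi'\|_0$. By the Diophantine condition,
$\|\Xi'\|_0\geq2^{-A_1j}$ in all cases.

Let $k_2$ be the last time before $k_1$ with
$\|\Xi'\|_{k_2}\geq2^{-A_1j}$. This norm changes by a factor at most $4$ per
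step. So $\|\Xi'\|_{k_2}\leq1$ and $k_1-k_2\geq5j/\beta$. By
\eqref{eq:plucker}, $\Xi'$ is attached to $[k_2,k_1]$ through (d). Its norm
decreases across this window, which is therefore bad. This contradiction
proves the claim.

\medskip\noindent
\emph{Step 5: counting.} Take one such window for each remaining run. Select
a disjoint subfamily greedily, longest first. Each remaining run then lies
within distance $(4R+1)j$ of a selected window of some length $j$. So the
selected lengths add up to at least $N/20R$.

The function $\log\Phi$ changes by a bounded amount per step. Hence a deep
window of length $j\geq\ell_0$ contains at least $c\beta j$ times that are
not thick, with $c$ depending only on $\MM$. As $\eta$ is small, the
selected windows that are not deep have total length at least $N/40R$.

For a fixed code and a fixed family of disjoint windows of this total
length, successive conditioning in \eqref{eq:bad} bounds the measure of the
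corresponding $s$ by $2^{-c_1N/80R}$. A family has at most $4\eta N+2$
endpoints. So for small $\eta$ and large $N$ there are at most
$2^{c_1N/160R}$ choices of a code and a family. Thus $Z_N$ has measure at
most $2^{-c_1N/160R}$.
\end{proof}

\subsection{Spectral measures}\label{sec:spectral}

\begin{lemma}\label{lem:poincare}
Given a compact set $K$ in a stratum and $\epsilon>0$, there are $\rho,C>0$
such that, on any $Y\in K$ and in its flat coordinates,
\[
\|f\|\leq C\bigl(\|\partial_xf\|+
\|\partial_yf-2\pi i\nu f\|_{L^2(Y(\rho))}\bigr)\qquad(f\in L^2(Y)),
\]
provided either that $\nu\,dy$ is at Hodge distance at least $\epsilon$ from
the integer lattice, or that $\nu=0$ and $\int f=0$.
\end{lemma}

\begin{proof}
Choose $\rho$ so that saddle connections are longer than $20\rho$. The map
$\psi_{4\rho}$ sends almost all of $Y\setminus Y(\rho)$ into $Y(\rho)$, so
$\|f\|\leq2\|f\|_{L^2(Y(\rho))}+4\rho\|\partial_xf\|$. In the second case,
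apply this and the Poincar\'e inequality on $Y(\rho)$ to $f-c$, where $c$ is
the mean over $Y(\rho)$, and use $\|f\|\leq\|f-c\|$.

In the first case we must bound $f$ by $df-2\pi i\nu f\,dy$ in
$L^2(Y(\rho))$. Multiplying $f$ by a suitable $\overline{u_{n,Y}}$ replaces
$\nu\,dy$ by a harmonic form $\theta$ of bounded Hodge norm. Such a form is
uniformly bounded on $Y(\rho)$.

If no uniform constant existed, we could take counterexamples
$(Y_j,\theta_j,f_j)$ with $f_j$ of norm one on $Y_j(\rho)$ and $Y_j\to Y$.
Identify the domains by maps whose bi-Lipschitz constants tend to one. By
Rellich's theorem, a subsequence of $f_j$ converges in $L^2$ to a non-zero
solution of $df=2\pi i\theta f$ on $Y(\rho)$. Here $\theta$ is a weak limit
of the $\theta_j$, and its class is not integral. But such a solution is a
multiple of $\exp(2\pi i\int\theta)$, so $\theta$ has integer periods, a
contradiction.
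\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:poly}]
Take $s$, $N$ and $\nu$ as in Proposition~\ref{prop:nonres}, and put
$Y_k=X_{s+i2^{-k}}$. Let $\rho$ be given by Lemma~\ref{lem:poincare} for
$K^+$ and $\epsilon/2$. Let $G$ be the spectral projection of $F$ to
$[\nu-2^{-N},\nu+2^{-N}]$ for the flow of $\xi_s$, normalized so that
$\|G\|=1$. Then $\sigma_F$ gives this interval the mass
$|\langle F,G\rangle|^2$, and $\|\xi_sG-2\pi i\nu G\|\leq2\pi2^{-N}$.

Let $\psi_r$ be the horizontal flow of $X$. Put $G_N=G$, and let $G_k$ be the
mean of $G_{k+1}\circ\psi_r$ over $|r|\leq2^{-k/2}\rho/4$. Then
$\|G_k\|\leq\|G_{k+1}\|$. On $Y_k$, the function $G_k$ is an average of
horizontal translates of $G$ by less than $\rho$. These translations commute
with $\xi_s$ on $Y_k(\rho)$, so
\[
2^{k/2}\|\xi_sG_k-2\pi i\nu G_k\|_{L^2(Y_k(\rho))}\leq2\pi2^{-N/2}.
\]
The spectral theorem for $\psi_r$ and the inequality
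$\sin^2t\leq3(1-\sin^2t/t^2)$ give
\[
2^{-k}\|\partial_xG_k\|^2\leq C\bigl(\|G_{k+1}\|^2-\|G_k\|^2\bigr).
\]
At a thick non-resonant time, Lemma~\ref{lem:poincare} on $Y_k$ now gives
$\|G_k\|^2\leq\theta\|G_{k+1}\|^2+C2^{-N}$ with a fixed $\theta<1$. At least
$\eta N/2$ such times lie in $[k_1,N)$, where $k_1=\lfloor\eta N/2\rfloor$.
So $\|G_{k_1}\|$ is exponentially small in $N$. Moreover
\[
|\langle F,G\rangle|\leq\|F\|\,\|G_{k_1}\|+\rho\,2^{-k_1/2}\|\partial_xF\|.
\]
This proves \eqref{eq:holder} for $r=2^{-N}$ and
$2^{-\eta N}\leq|\nu|\leq2^{\eta N}$.

The same argument works for $\nu=0$, using all thick times, because the
$G_k$ have zero mean. If $|\nu|<2^{-\eta N}$, we enclose the interval in one
of radius $2^{1-\eta N}$ centered at $0$. If $|\nu|>2^{\eta N}$, we use
$\int t^2d\sigma_F(t)=O(\|F\|_\Sob^2)$. After decreasing $\alpha$, we obtain
\eqref{eq:holder} for all $\nu$ and $r$, with only $C$ depending on $s$.
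\end{proof}

\section{Directions with eigenfunctions in quadratic Veech surfaces}

Let $X$ be as in Theorem~\ref{thm:exact}, and let $V'$ be the conjugate of
$V$. We recall some facts from \cite{Mo06} and \cite[Section 2]{AD}. The
space $V\oplus V'$ is rational, and neither summand contains a non-zero
rational class. The affine group acts on the summands through $\gamma$ and
$\gamma^\sigma$. The plane $V'$ lies in $V^\perp$ and is a subvariation of
Hodge structure.

Let $\HH'$ be the hyperbolic plane of Euclidean norms of determinant one on
$V'$. The distance between two norms is the maximum of the absolute value of
the logarithm of their ratio. Restricting $\|\cdot\|_z$ to $V'$ defines the
period map $\varphi:\HH\to\HH'$. It is holomorphic, $1$-Lipschitz and
$\Gamma$-equivariant.

Put $o=i$, $o'=\varphi(o)$, $|\gamma|=d(o,\gamma o)$ and
$\Gamma_1=\{\gamma:d(o',\gamma o')\leq1\}$. The limit superior in
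Theorem~\ref{thm:exact} is
\[
\delta=\limsup_{T\to\infty}\frac1{2T}
\log\#\{\gamma\in\Gamma_1:\ |\gamma|\leq T\}.
\]
It does not depend on the bound $1$, nor on the norms used: the set defined
by one bound is covered by finitely many translates of the set defined by
another.

\subsection{Counting}
The following pairing argument is of the kind used to study the cogrowth of
normal subgroups.

\begin{lemma}\label{lem:count}
Let $\beta>\max(\delta,1/2)$. For every ball $B\subset\HH'$ of radius $r$,
\[
\#\{\gamma:\ |\gamma|\leq T,\ \gamma o'\in B\}\leq C_\beta\,e^{r+2\beta T}.
\]
Moreover $\delta\geq1-\lambda/2>1/2$.
\end{lemma}

\begin{proof}
Two balls of radius $T$ with centers at distance $t\leq2T$ meet inside a
ball of radius $T-t/2+O(1)$, which contains $O(e^{2T-t})$ orbit points. So
the number of pairs with $|\gamma_1|,|\gamma_2|\leq T$ and
$\gamma_1^{-1}\gamma_2\in\Gamma_1$ is at most
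\[
C\sum_{\gamma\in\Gamma_1,\ |\gamma|\leq2T}e^{2T-|\gamma|}=O(e^{4\beta T}).
\]
Partition $B$ into $O(e^{2r})$ sets of diameter at most one and apply the
Cauchy--Schwarz inequality. This gives the first assertion.

By Oseledets' theorem, $d(o',\varphi(z_t))/t\to\lambda$ along almost every
ray $z_t$ from $o$. Also, large circles equidistribute in
$\Gamma\backslash\HH$. So, given $\epsilon>0$, for large $T$ there are at
least $ce^{2T}$ elements with $|\gamma|\leq T$ and
$d(o',\gamma o')\leq(\lambda+\epsilon)T$. Hence
$2\leq\lambda+\epsilon+2\beta$ for every $\beta>\max(\delta,1/2)$. Since
$\lambda<1$, the second assertion follows.
\end{proof}

\subsection{The upper bound}
Fix $\beta>\delta$. Choose an invariant family of disjoint open horoballs
in $\HH$ whose complement contains $o$ and is cocompact.

On each horoball, $\varphi$ is at bounded distance from an isometry. Indeed,
choose coordinates in which the parabolic generator is $z\mapsto z+1$ and
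its conjugate is $w\mapsto w\pm1$. Then $e^{2\pi i\varphi}$ is a bounded
holomorphic function of $e^{2\pi iz}$, without zeros in the punctured disc
and with winding number $\pm1$. So it has a simple zero at the origin, and
$\varphi(z)=z+O(1)$.

We claim that for each unit ball $B\subset\HH'$, the set of $z$ with
$d(o,z)\leq T$ and $\varphi(z)\in B$ is covered by $O(Te^{2\beta T})$ unit
balls. Let $z'$ be the last point of $[o,z]$ outside the horoballs. Put
$\ell=\lfloor d(z',z)\rfloor$, and choose $\gamma o$ at bounded distance
from $z'$. For given $\ell$, Lemma~\ref{lem:count} leaves
$O(e^{\ell+2\beta(T-\ell)})=O(e^{2\beta T})$ choices for $\gamma$. Either
$z=z'$, or $z$ lies in one of boundedly many horoballs near $\gamma o$. In
each of these, $\varphi^{-1}(B)$ has bounded diameter. This proves the
claim.

Apart from countably many, all directions on $X$ are uniquely ergodic and
have no saddle connection \cite{Ve89}. Consider such a direction with an
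eigenvalue $\nu\neq0$, and let $z_t$ be the corresponding ray from $o$.
Rotate the direction to be vertical. By \cite[Sections 3 and 4.1]{AD}, there
is a non-zero integer class $n\in V\oplus V'$ with
$\|n-\nu\,dy\|_{z_t}\to0$ along a sequence of times. Thus
$\inf_t\|v\|_{z_t}=0$ for $v=n^\perp\neq0$. There are countably many such
$v$, so we fix one.

Identify $\HH'$ with the upper half-plane so that $o'=i$ and
$\Im\varphi(z)$ is proportional to $\|v\|_z^{-2}$. There are arbitrarily
large $T$ at which $\Im\varphi(z_T)=\max_{t\leq T}\Im\varphi(z_t)$. Since
$|\frac d{dt}\varphi(z_t)|\leq2\Im\varphi(z_t)$, for $N=\lceil T\rceil$ the
point $\varphi(z_T)$ lies in
\[
\{w:\ 1\leq\Im w\leq e^{2N},\ |\Re w|\leq2N\Im w\}.
\]
This region is covered by $O(N^2)$ unit balls. By the claim, for infinitely
many $N$ the direction lies in one of $O(N^3e^{2\beta N})$ given arcs of
length $O(e^{-2N})$. Therefore $\HD(\NWM(X))\leq\delta$.

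\subsection{The lower bound}
We use a tree construction in the style of \cite{BJ}. Fix a non-zero integer
class $n\in V\oplus V'$, put $v=n^\perp$, and let $0<\beta<\delta$. For
arbitrarily large $T$, at least $e^{2\beta T}$ elements $\gamma\in\Gamma_1$
have $T-1\leq|\gamma|\leq T$.

The group $\Gamma$ fixes no point of the closed disc. By compactness there
is a finite set $\mathcal C\subset\Gamma$ such that, for all
$g,\gamma\in\Gamma$, some $c\in\mathcal C$ keeps $g^{-1}o$ and $c\gamma o$ a
definite Euclidean distance apart in the disc model. Then
$|gc\gamma|\geq|g|+|\gamma|-O(1)$.

The group $\Gamma^\sigma$ is Zariski dense, and it is not discrete because
$\Gamma_1$ is infinite. So it is dense in $\SL(2,\R)$. By compactness again,
there is a finite set $\mathcal A\subset\Gamma$ such that, for each $g$, some
$a\in\mathcal A$ satisfies
$\|v\|_{gao}\leq\frac12e^{-1-\max_{\mathcal C}|c|}\|v\|_{go}$.

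Given $g$, each of our elements $\gamma\in\Gamma_1$ thus yields an element
$b=c\gamma a$ with
\[
|b|\leq T+D,\qquad|gb|\geq|g|+T-D,\qquad
\|v\|_{gbo}\leq\tfrac12\|v\|_{go},
\]
where $D$ is independent of $T$. For any $D'$ we can keep
$p\geq c(D')e^{2\beta T}$ of them, with the points $bo$ pairwise at least
$D'$ apart. Call the elements $gb$ the children of $g$, and start from the
identity.

Along a branch $(g_k)$, the Gromov product of $g_ko$ and $g_{k+1}o$ at $o$ is
at least $|g_k|-D$. So the angle between them is $O(e^{-2|g_k|})$. Hence
$g_ko$ converges to a boundary point $s$ and stays within a distance $D_1$
of the ray $[o,s)$, where $D_1$ depends only on $D$.

Take $D'=4D_1+2D+1$. If two branches separate after $g_k$, their rays are at
least one unit apart at time $|g_k|+T$. Their endpoints are then at an angle
at least $ce^{-2(k+1)(T+D)}$. By the mass distribution principle, the set of
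endpoints has dimension at least $\log p/(2T+2D)$. This can be made
arbitrarily close to $\delta$.

It remains to construct an eigenfunction for an endpoint $s\neq\infty$.
Write $\omega_k=\omega_{v,g_ko}$ and $\omega_{k+1}-\omega_k=dh_k$, with $h_k$
continuous. Up to affine homeomorphisms there are finitely many pairs
$(g_ko,g_{k+1}o)$, and for each pair $h_k$ depends linearly on the class. So
we may take $\sup|h_k|=O(\|v\|_{g_ko})=O(2^{-k})$.

With suitable constant factors, the maps $u_k=u_{n,g_ko}$ therefore converge
uniformly to a continuous $f$ with $|f|=1$. For $\nu=n^\parallel(\xi_s)$ we
have
\[
\xi_su_k-2\pi i\nu u_k=2\pi i\,\omega_k(\xi_s)\,u_k .
\]
The right side tends to zero in $L^2$, because the length of $\xi_s$ on
$X_{g_ko}$ is bounded and $\|v\|_{g_ko}\to0$. Hence $f$ is an eigenfunction
with eigenvalue $\nu$. As $n^\parallel\neq0$, we have $\nu\neq0$ for all but
at most one $s$. This completes the proof of Theorem~\ref{thm:exact}.\qed

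\begin{thebibliography}{KMS86}

\bibitem[AA+21]{AAEKMU} H. Al-Saqban, P. Apisa, A. Erchenko, O. Khalil,
S. Mirzadeh, C. Uyanik, \textit{Exceptional directions for the Teichm\"uller
geodesic flow and Hausdorff dimension}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[ACF]{ACF} F. Arana-Herrera, J. Chaika, G. Forni, \textit{Weak mixing
in rational billiards}, arXiv:2410.11117.

\bibitem[At06]{At} J. Athreya, \textit{Quantitative recurrence and large
deviations for Teichm\"uller geodesic flow}, Geom. Dedicata \textbf{119}
(2006).

\bibitem[Au15]{Au} D. Aulicino, \textit{Affine manifolds and zero Lyapunov
exponents in genus 3}, Geom. Funct. Anal. \textbf{25} (2015).

\bibitem[AD16]{AD} A. Avila, V. Delecroix, \textit{Weak mixing directions in
non-arithmetic Veech surfaces}, J. Amer. Math. Soc. \textbf{29} (2016)
1167--1208.

\bibitem[AF07]{AF} A. Avila, G. Forni, \textit{Weak mixing for interval
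exchange transformations and translation flows}, Ann. of Math. \textbf{165}
(2007) 637--664.

\bibitem[Ba07]{Ba} M. Bainbridge, \textit{Euler characteristics of
Teichm\"uller curves in genus two}, Geom. Topol. \textbf{11} (2007).

\bibitem[BJ97]{BJ} C. Bishop, P. Jones, \textit{Hausdorff dimension and
Kleinian groups}, Acta Math. \textbf{179} (1997) 1--39.

\bibitem[BS21]{BS} A. Bufetov, B. Solomyak, \textit{H\"older regularity for
the spectrum of translation flows}, J. \'Ec. polytech. Math. \textbf{8}
(2021).

\bibitem[CF26]{CF} J. Chaika, G. Forni, \textit{Weakly mixing polygonal
billiards}, Ann. of Math. \textbf{203} (2026) 695--735.

\bibitem[EMM15]{EMM} A. Eskin, M. Mirzakhani, A. Mohammadi,
\textit{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$
action on moduli space}, Ann. of Math. \textbf{182} (2015) 673--721.

\bibitem[Fo02]{Fo02} G. Forni, \textit{Deviation of ergodic averages for
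area-preserving flows on surfaces of higher genus}, Ann. of Math.
\textbf{155} (2002) 1--103.

\bibitem[Fo22]{Fo22} G. Forni, \textit{Twisted translation flows and
effective weak mixing}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[Fo23]{Fo23} G. Forni, \textit{Effective unique ergodicity and weak
mixing of translation flows}, arXiv:2311.02714.

\bibitem[KMS86]{KMS} S. Kerckhoff, H. Masur, J. Smillie, \textit{Ergodicity
of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124}
(1986) 293--311.

\bibitem[Mak90]{Mak} N. Makarov, \textit{Probability methods in the theory of
conformal mappings}, Leningrad Math. J. \textbf{1} (1990) 1--56.

\bibitem[Ma86]{Ma86} H. Masur, \textit{Closed trajectories for quadratic
differentials with an application to billiards}, Duke Math. J. \textbf{53}
(1986) 307--314.

\bibitem[Ma92]{Ma92} H. Masur, \textit{Hausdorff dimension of the set of
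nonergodic foliations of a quadratic differential}, Duke Math. J.
\textbf{66} (1992) 387--442.

\bibitem[Mo06]{Mo06} M. M\"oller, \textit{Variations of Hodge structures of a
Teichm\"uller curve}, J. Amer. Math. Soc. \textbf{19} (2006) 327--344.

\bibitem[Mo14]{Mo14} M. M\"oller, \textit{Prym covers, theta functions and
Kobayashi curves in Hilbert modular surfaces}, Amer. J. Math. \textbf{136}
(2014).

\bibitem[Ve84]{Ve84} W. Veech, \textit{The metric theory of interval exchange
transformations I}, Amer. J. Math. \textbf{106} (1984) 1331--1359.

\bibitem[Ve89]{Ve89} W. Veech, \textit{Teichm\"uller curves in moduli space,
Eisenstein series and an application to triangular billiards}, Invent. Math.
\textbf{97} (1989) 553--583.

\end{thebibliography}
\end{document}
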